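\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}

\title{Sharp conditions for the null-controllability\\ of the weakly dissipative fractional heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $(\partial_t+(-\Delta)^{\alpha/2})f=\one_\omega u$ for $\alpha\le1$. On every Riemannian manifold, in particular on every open subset of $\R^d$, it is not null-controllable if $\omega$ is not dense. The same holds for a class of symbols that contains $\xi\log\xi$.

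On $\R$ and $\T$ we treat all measurable sets $\omega$. For $\alpha=1$ we compute the minimal time of null-controllability: it is $1/\pi$ times an explicit $\log\log$ integral. For $1/2<\alpha<1$, null-controllability is characterized by a Wiener-type integral. For $0<\alpha\le1/2$ this integral condition is sufficient but not necessary. For every $0<\alpha<1$, the critical size of $|\omega\cap I|$ on short intervals $I$ is $\exp(-|I|^{-\alpha/(1-\alpha)})$.
\end{abstract}

\section{Introduction}
\subsection{The null-controllability problem}
Let $\Omega$ be a smooth Riemannian manifold, not necessarily complete, and let $L$ be a nonnegative self-adjoint extension of $-\Delta|_{C_c^\infty(\Omega)}$. One may think of any open subset of $\R^d$ with Dirichlet or Neumann conditions. With $A=\sqrt L$ and $\omega\subset\Omega$ measurable, the \emph{fractional heat equation} is
\begin{equation}\label{eq:heat}
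(\partial_t+A^\alpha)f=\one_\omega u,\qquad f(0)=f_0\in L^2(\Omega).
\end{equation}

\begin{definition}
The equation is \emph{null-controllable on $\omega$ in time $T$} if each $f_0\in L^2(\Omega)$ admits a control $u\in L^2((0,T)\times\omega)$ for which $f(T)=0$. The infimum of such times is denoted by $T_*(\omega)\in[0,+\infty]$.
\end{definition}

By duality \cite[Theorem 2.44]{Coron}, null-controllability in time $T$ amounts to the observability inequality
\begin{equation}\label{eq:obs}
\|g(T)\|_{L^2(\Omega)}\le C\|g\|_{L^2((0,T)\times\omega)}\qquad\text{for all } g(t)=e^{-tA^\alpha}g(0).
\end{equation}
Koenig \cite{K20} proved that $T_*(\omega)=+\infty$ when $\alpha<1$, $\Omega=\R^d\times\T^{d'}$ and $\omega$ is not dense. We remove the restriction on $\Omega$ and reach the endpoint $\alpha=1$. In dimension one, we also remove the assumption on $\omega$.

\subsection{Statement of the results}
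\begin{theorem}\label{th:heat}
Let $\Omega$ and $L$ be as above and $0\le\alpha\le1$. If $\omega$ is not dense in $\Omega$, then $T_*(\omega)=+\infty$.
\end{theorem}

This is a special case of a result on general symbols.

\begin{theorem}\label{th:gen}
Let $K>0$ and let $D\subset\{\Re\xi>0\}$ be a connected open set containing $\mathcal C=\{\Re\xi>K,\ |\Im\xi|<K^{-1}\Re\xi\}$. Let $\rho$ be a Borel function on $D\cup[0,\infty)$, holomorphic on $D$, with $\inf_{[0,\infty)}\Re\rho>-\infty$. Assume one of the following.
\begin{enumerate}
\item[(a)] $\rho(\xi)=o(|\xi|)$ as $|\xi|\to\infty$ in $\mathcal C$.
\item[(b)] $\inf_D\Re\rho>-\infty$, and there is a map $\psi$ with values in $D$, holomorphic near $\{\Re\mu\ge0\}$, such that $|\psi(\mu)|\to\infty$ as $|\mu|\to\infty$ and $\int_\R|\Im\psi(is)|(1+s^2)^{-1}ds=+\infty$.
\end{enumerate}
If $\omega$ is not dense in $\Omega$, there is no $T>0$ in which $(\partial_t+\rho(A))f=\one_\omega u$ is null-controllable.
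\end{theorem}

Condition (a) is the hypothesis of \cite{K20}. It includes the fractional Schr\"odinger equations $\rho(\xi)=i\xi^\alpha$, $\alpha<1$. Condition (b), with $D=\{\Re\xi>0\}$ and $\psi(\mu)=1+\mu$, gives Theorem~\ref{th:heat}.

Condition (b) also holds for $\rho(\xi)=\xi\log\xi$. Take for $D$ the component of $\{\Re\xi>0,\ \Re\rho>0\}$ containing $(1,\infty)$, and $\psi(\mu)=e^{\mathrm w(1+\mu)}$, where $\mathrm w$ is the principal Lambert function. Then $|\Im \mathrm w(1+\mu)|<\pi/2$, $\rho(\psi(\mu))=1+\mu$ and $\psi(is)\sim is/\log|s|$.

\medskip
Now let $\Omega=\R$ or $\T=\R/2\pi\Z$. We identify subsets of $\T$ with periodic subsets of $\R$. We write $|E|$ for the Lebesgue measure of $E$, and $[x,x+r]$ for the segment between $x$ and $x+r$, whatever the sign of $r$. For $0<|r|\le1/4$, let
\[
N_\omega(x,r)=\log\frac1{|\omega\cap[x,x+r]|}\in(1,+\infty],\qquad
\Theta_\alpha(x,r)=\begin{cases}\big(N_\omega(x,r)/|r|\big)^{1-\alpha}&\text{if }\alpha<1,\\ \log N_\omega(x,r)&\text{if }\alpha=1,\end{cases}
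\]
and
\[
W_\alpha(\omega)=\lim_{\epsilon\to0}\ \sup_x\int_{-\epsilon}^{\epsilon}\Theta_\alpha(x,r)\,dr,\qquad
S_\alpha(\omega)=\limsup_{r\to0}\ \sup_x\,|r|^\alpha N_\omega(x,r)^{1-\alpha}.
\]
Our main result is the following.

\begin{theorem}\label{th:main}
Let $\Omega=\R$ or $\T$, and let $\omega\subset\Omega$ be any measurable set. Below, $c_\alpha,C_\alpha>0$ depend only on $\alpha$.
\begin{enumerate}
\item If $\alpha=1$, then
\[
T_*(\omega)=\frac1\pi W_1(\omega)=\frac1\pi\lim_{\epsilon\to0}\ \sup_x\int_{-\epsilon}^\epsilon\log\log\frac1{|\omega\cap[x,x+r]|}\,dr .
\]
\item If $1/2<\alpha<1$, then $c_\alpha W_\alpha(\omega)\le T_*(\omega)\le C_\alpha W_\alpha(\omega)$.
\item If $0<\alpha\le1/2$, then $c_\alpha S_\alpha(\omega)\le T_*(\omega)\le C_\alpha W_\alpha(\omega)$.
\end{enumerate}
\end{theorem}

So, for $1/2<\alpha\le1$, the equation is null-controllable in some time if and only if $W_\alpha(\omega)<\infty$, and in every time if and only if $W_\alpha(\omega)=0$. For $\alpha=1$, every positive minimal time occurs (Appendix~\ref{app:time}). It is natural to expect the same criterion for every $\alpha$, but the range $\alpha>1/2$ is exact.

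\begin{theorem}\label{th:counter}
Let $0<\alpha\le1/2$ and $\Omega=\R$ or $\T$. There is an open set $\omega$ with $T_*(\omega)=0$ and $W_\alpha(\omega)=+\infty$.
\end{theorem}

For $\alpha\le1/2$ we do not obtain a necessary and sufficient condition. The two bounds are nevertheless close, since $W_\alpha$ integrates against $dr/|r|$ the quantity that appears in $S_\alpha$. They immediately give the critical exponent in the whole range.

\begin{corollary}\label{cor}
Let $\Omega=\R$ or $\T$, $0<\alpha<1$ and $\beta=\alpha/(1-\alpha)$. If $T_*(\omega)<\infty$, there is $C$ such that $|\omega\cap I|\ge\exp(-C|I|^{-\beta})$ for all short intervals $I$. If this bound holds with some $\beta'<\beta$ in place of $\beta$, then $T_*(\omega)=0$.
\end{corollary}

We do not decide what happens at $T=T_*(\omega)$, and our proof of Theorem~\ref{th:main} is specific to dimension one.

\subsection{Bibliographical comments}
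\subsubsection{Control sets that are not dense}
For $\alpha>1$, the method of Lebeau and Robbiano \cite{LR} gives null-controllability from every nonempty open subset of a compact connected manifold \cite{MZ,Miller}. Its refinement by Duyckaerts and Miller \cite[Theorem 6.1]{DM} covers symbols that grow like $\xi(\log\xi)^\kappa$ with $\kappa>1$. Theorem~\ref{th:gen} shows that $\kappa=1$ cannot be included.

For $\alpha\le1$, the negative results of \cite{MZ,Miller} concern scalar controls. For internal controls, Koenig treated $\alpha=1$ on $\T$ in \cite{K17}, and the symbols (a) on $\R^d\times\T^{d'}$ in \cite{K20}. The latter article leaves open the case of domains, that of $\alpha=1$ outside $\T$, and that of fractional Schr\"odinger equations on manifolds. The case $\alpha=1$, $\Omega=\R$ was then settled by Lissy \cite{Lissy} and in Koenig's thesis (see \cite[Section 1.1]{AK}). Hartmann and Koenig \cite{HK} studied which data can be steered to zero from an arc of $\T$ when $\alpha=1$. Theorem~\ref{th:gen} answers the three questions in general.

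\subsubsection{Dense control sets}
The closest work to Theorem~\ref{th:main} is that of Alphonse and Koenig \cite{AK}, who discovered that dense sets may suffice when $\alpha\le1$. They work on $\R^d$ and with general symbols. In the terms of Corollary~\ref{cor}, they prove that any exponent $\beta'<\alpha$ is sufficient, and that for $\alpha<1$ the exponent $2\alpha/(1-\alpha)$ is necessary. They state the critical case $\alpha=1$ as an open problem \cite[Example 8]{AK}. In dimension one, we move both exponents to $\alpha/(1-\alpha)$ and solve the critical case.

\subsubsection{Origin of the tools}
The formula for $\alpha=1$ is a relative of Levinson's $\log\log$ theorem \cite[Chapter VII]{Koosis}. The iteration in Section~\ref{sec:local} adapts Domar's proof of that theorem \cite{Domar}; see \cite{LP} for its use in elliptic equations. The test functions of Section~\ref{sec:lower} are in the spirit of the constructions that prove its sharpness \cite{Beurling,Koosis}. Using $x$ as the evolution variable is familiar from the flatness approach \cite{MRR}. Estimating functions of $A$ through the finite speed of propagation is the method of Cheeger, Gromov and Taylor \cite{CGT}. The mechanism behind Theorem~\ref{th:counter} is that of Szeg\H o's theorem.

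\subsection{Structure of the article}
Section~\ref{sec:informal} explains where $W_\alpha$ comes from. Section~\ref{sec:tech} proves a decay estimate between two well-observed points. Theorem~\ref{th:gen} is proved in Section~\ref{sec:gen}, which can be read independently. Theorem~\ref{th:main} is proved in Section~\ref{sec:main}, and Theorem~\ref{th:counter} in Appendix~\ref{app:counter}.

\section{Informal presentation of the proof}\label{sec:informal}
This section is only a guide, and the proofs do not rely on it. Let $g$ be a solution whose observation has size $1$. Then $|g|\le e^N$ on all of $\omega$ except a part of measure about $e^{-2N}$. So $g$ can exceed $e^N$ only on intervals where $\omega$ has exponentially small measure. Suppose that $g$ is as large as $e^{2N}$ inside such an interval, of length $r$. To come down to $e^N$ at the endpoints, it must have frequency at least of order $N/r$. It then dissipates at rate $(N/r)^\alpha$, and loses the factor $e^N$ in a time of order
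\[
\delta=r^\alpha N^{1-\alpha}.
\]
As $N$ runs through a geometric sequence, the relevant intervals are nested. The sum of the times $\delta$ is comparable to the integral that defines $W_\alpha$. When $\alpha=1$, $g$ is harmonic in $(t,x)$, and $\log|g|$ decays like $e^{-\pi t/r}$ in a strip of width $r$. This accounts for the factor $1/\pi$.

To build a solution that uses all these scales one after the other, we rotate its Fourier integral to the rays $\arg\xi=\pm\pi/(2\alpha)$, on which $|e^{-t\xi^\alpha}|=1$. During this rotation $e^{ix\xi}$ keeps decaying for $\pm x>0$ exactly when $\alpha>1/2$.

\section{Some technical estimates}\label{sec:tech}
In this section $0<\alpha\le1$ and $p=1/\alpha$.

\subsection{The framework: functional calculus in time}
Let $\mathcal S$ be the space of the solutions
\[
h(t,x)=\int e^{ix\xi-t|\xi|^\alpha}d\nu(\xi),\qquad t\ge0,\ x\in\R,
\]
where $\nu$ is a finite complex measure with compact support in $\{|\xi|\ge1\}$. Periodic solutions are allowed. For fixed $x$, the function $h(\cdot,x)$ has the form $v(s)=\int e^{-s\mu}d\sigma(\mu)$, with a unique measure $\sigma$ compactly supported in $[1,\infty)$. For such functions we set
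\[
\Phi(B)v(s)=\int\Phi(\mu)e^{-s\mu}d\sigma(\mu),\qquad [v]_t=\Big(\int_t^\infty e^s|v(s)|^2ds\Big)^{1/2}.
\]
Thus $B=-\partial_t$, and on $\mathcal S$ we have $B=A^\alpha$ and $\partial_x^2=-B^{2p}$. We write $[h]_{t,x}=[h(\cdot,x)]_t$ and $[h]_{t,I}=\sup_{x\in I}[h]_{t,x}$. The quantity $[h]_{t,x}$ is bounded, continuous in $x$, and nonincreasing in $t$.

\begin{lemma}\label{lem:calc}
If $\Phi$ is holomorphic and bounded on $\Pi=\{\Re\mu>1/2\}$, then $[\Phi(B)v]_t\le\sup_\Pi|\Phi|\,[v]_t$.
\end{lemma}
\begin{proof}
By translation we may take $t=0$. If $k\in L^2(0,\infty)$ has Laplace transform $\mathcal Lk$, then
\[
\int_0^\infty e^{s/2}\,\Phi(B)v(s)\,k(s)\,ds=\int\Phi(\mu)\,\mathcal Lk(\mu-\tfrac12)\,d\sigma(\mu).
\]
By the Paley--Wiener theorem, $\Phi(\cdot+\frac12)\mathcal Lk=\mathcal Lk_1$ with $\|k_1\|\le\sup|\Phi|\,\|k\|$. The right-hand side equals $\int_0^\infty e^{s/2}v(s)k_1(s)\,ds$, and the lemma follows by duality.
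\end{proof}

\begin{lemma}\label{lem:div}
There are $c,C>0$, depending only on $\alpha$, such that for all $\delta\ge0$ and all real $k$ with $|k|\ge1$,
\[
e^{-\delta\mu}=(k^2-\mu^{2p})Q(\mu)+R(\mu)\quad\text{on }\Pi,
\]
where $Q,R$ are holomorphic, $|Q|\le C/|k|$ and $|R|\le Ce^{-c\delta|k|^\alpha}$.
\end{lemma}
\begin{proof}
The zeros of $1-z^{2p}$ in $\{\Re z\ge0\}$ are simple and finite in number. Let $z_j$ be those with positive real part. Let $b(z)=\prod_j(z-z_j)/(z+\bar z_j)$, and let $b_j$ be this product without its $j$th factor. The only other possible zeros are $\pm i$, so
\[
|1-z^{2p}|\ge c\,|b(z)|\min(1,\Re z)\qquad(\Re z>0).
\]
Put $\kappa=|k|^\alpha$ and $R(\mu)=\sum_je^{-\delta\kappa z_j}b_j(\mu/\kappa)/b_j(z_j)$, which satisfies the stated bound. The function $e^{-\delta\mu}-R(\mu)$ is bounded by $C$ on $\{\Re\mu>0\}$ and vanishes at the points $\kappa z_j$. Hence it is bounded by $C|b(\mu/\kappa)|$. Its quotient $Q$ by $k^2(1-(\mu/\kappa)^{2p})$ is therefore at most $C\kappa/k^2\le C/|k|$ on $\Pi$.
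\end{proof}

\subsection{Cauchy data at the endpoints of an interval}
\begin{definition}
An interval $I=(a,b)$ with $0<|I|\le1$ is \emph{$N$-admissible} for $h\in\mathcal S$ if the closed set $E=\{x:[h]_{0,x}\le e^N\}$ satisfies
\[
|E\cap[a,a+w]|\ge e^{-N}w\quad\text{and}\quad|E\cap[b-w,b]|\ge e^{-N}w\qquad\text{for }0<w\le|I|.
\]
In particular, $a,b\in E$.
\end{definition}

\begin{hypothesis}\label{hyp}
We are given an integer $m\ge4$, and we set $n=\lceil2mp\rceil$ and $\ell=4m(m+1)$. The number $N$ is large enough, depending only on $m$ and $\alpha$, and $M=e^{\ell N}$. The interval $I=(a,b)$ is $N$-admissible for $h\in\mathcal S$, and $t\ge0$ is such that
\[
[(1+B)^nh]_{t,I}\le M.
\]
\end{hypothesis}

By Lemma~\ref{lem:calc}, this hypothesis implies
\begin{equation}\label{eq:der}
[\partial_x^{2j}h]_{t,I}=[B^{2jp}h]_{t,I}\le M\qquad(0\le j\le m).
\end{equation}

\begin{lemma}\label{lem:cauchy}
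Under Hypothesis~\ref{hyp}, either $[h]_{t,I}\le M^{1/m}$, or
\begin{equation}\label{eq:cauchy}
|I|\ge M^{-1/(2m)},\qquad[\partial_xh]_{t,a}\le M^{1/m},\qquad[\partial_xh]_{t,b}\le M^{1/m}.
\end{equation}
\end{lemma}
\begin{proof}
Let $w=\min(|I|,M^{-1/(2m)})$, and let $P$ be the Taylor polynomial of degree $2m-1$ of $x\mapsto h(\cdot,x)$ at $a$. By \eqref{eq:der}, $[h-P]_{t,x}\le Mw^{2m}\le1$ on $[a,a+w]$. The set $E\cap[a,a+w]$ has measure at least $e^{-N}w$, so it contains $2m$ points at mutual distances at least $e^{-N}w/(2m)$. At these points $[P]_{t,x}\le e^N+1$. Lagrange interpolation gives, on $[a,a+w]$,
\[
1+[P]_{t,x}+w[\partial_xP]_{t,x}\le C_me^{2mN}\le e^{(2m+2)N}=M^{1/(2m)}.
\]
If $w=|I|$, this yields the first alternative. Otherwise $w=M^{-1/(2m)}$, and it yields the bound on $\partial_xh(\cdot,a)=\partial_xP(\cdot,a)$. The endpoint $b$ is treated in the same way.
\end{proof}

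\subsection{Decay inside an admissible interval}
\begin{proposition}\label{prop:strip}
Assume Hypothesis~\ref{hyp}. Then $[h]_{t+\delta,I}\le M^\theta$ in each of the following cases:
\begin{enumerate}
\item $m=4$, $\theta=3/4$ and $\delta=C_0|I|^\alpha N^{1-\alpha}$, where $C_0$ depends only on $\alpha$;
\item $\alpha=1$, $\theta=4/m$ and $\delta=\pi^{-1}|I|\log m$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:cauchy} we may assume \eqref{eq:cauchy}, and by translation that $I=(0,r)$. Steps 1 to 3 treat the first case, in which $M=e^{80N}$, $M^{1/m}=e^{20N}$ and $r\ge e^{-10N}$.

\step{Step 1: high frequencies.}
Let $v_k(s)=\int_0^re^{-ikx}h(s,x)\,dx$. Two integrations by parts give
\[
(k^2-B^{2p})v_k=e^{-ikx}(\partial_xh+ikh)\Big|_{x=0}^{x=r}.
\]
For real $k$ with $|k|\ge1$, the norm $[\,\cdot\,]_t$ of the right-hand side is at most $4|k|e^{20N}$, and $[v_k]_t\le M$. By Lemmas~\ref{lem:calc} and~\ref{lem:div},
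\[
[v_k]_{t+\delta}=e^{\delta/2}[e^{-\delta B}v_k]_t\le Ce^{\delta/2}\big(e^{20N}+e^{-c\delta|k|^\alpha}M\big).
\]
Choose $C_0=80/c$ and $\lambda=N/r$, so that $c\delta\lambda^\alpha=80N$. Since $\delta\le C_0N^{1-\alpha}=o(N)$, we get $[v_k]_{t+\delta}\le e^{21N}$ for real $k$ with $|k|\ge\lambda$.

\step{Step 2: low frequencies.}
The map $k\mapsto v_k$ is entire, with $[v_k]_{t+\delta}\le Me^{r|\Im k|}$. On the plane slit along $\{k\in\R:|k|\ge\lambda\}$, we have $\Re\sqrt{\lambda^2-k^2}\ge|\Im k|$. So $e^{-r\sqrt{\lambda^2-k^2}}v_k$ is bounded and holomorphic there, and its norm on the slits is at most $e^{21N}$. The Phragm\'en--Lindel\"of principle gives
\[
[v_k]_{t+\delta}\le e^{r\lambda}e^{21N}=e^{22N}\qquad\text{for all }k\in\R.
\]

\step{Step 3: return to $h$.}
Let $h_0$ be affine in $x$ and equal to $h$ at $x=0$ and $x=r$, so that $[h_0]_{t,I}\le e^N$. Expand $h-h_0=\sum_{j\ge1}c_j(s)\sin(j\pi x/r)$ on $I$. Step 2 gives $[c_j]_{t+\delta}\le2r^{-1}e^{22N}+2e^N\le4e^{32N}$. Two integrations by parts and \eqref{eq:der} give $[c_j]_{t+\delta}\le Mj^{-2}$. Splitting the sum at $j=e^{24N}$, we find
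\[
[h]_{t+\delta,I}\le e^N+6e^{56N}\le e^{60N}=M^{3/4}.
\]

\step{Step 4: the second case.}
The parts of $h$ with positive and negative frequencies are $h_\pm=\frac12(h\mp iB^{-1}\partial_xh)$. By \eqref{eq:der} and \eqref{eq:cauchy}, $[\partial_xh]_{t,I}\le2M$. By Lemma~\ref{lem:calc}, $[h_\pm]_{s,x}$ is then at most $3M$ in the half-strip $\{s>t,\ 0<x<r\}$, and at most $3M^{1/m}$ on its two infinite sides.

Now $h_\pm(s,x)$ is an entire function of $z=s\mp ix$, and $[h_\pm]_{s,x}$ is the norm of the holomorphic $L^2(0,\infty)$-valued map $z\mapsto e^{(\cdot+z)/2}h_\pm(\cdot+s,x)$. So $\log[h_\pm]_{s,x}$ is subharmonic. Seen from $(t+\delta,x)$, the base of the half-strip has harmonic measure
\[
\frac2\pi\arctan\frac{\sin(\pi x/r)}{\sinh(\pi\delta/r)}\le\frac2m.
\]
The two-constants theorem gives $[h]_{t+\delta,I}\le6M^{3/m}\le M^{4/m}$.
\end{proof}

\section{Non-null-controllability on a manifold}\label{sec:gen}
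\begin{proof}[Proof of Theorem~\ref{th:gen}]
We assume null-controllability in time $T$ and look for a contradiction.

\step{Step 1: decay of the resolvent.}
Choose $a>0$ and a relatively compact geodesic ball of radius $3a$ that does not meet $\omega$. Fix $\phi\in L^2(\Omega)$ of norm $1$, \emph{not smooth}, and supported in the concentric ball of radius $a$. Then $\cos(sA)\phi=0$ on $\omega$ for $|s|\le a$. Indeed, for smooth data supported in the small ball, the classical solution of the wave equation is compactly supported in the large ball during that time. It thus solves $w''+Lw=0$, and agrees with the solution given by the functional calculus. The claim follows by density.

Let $R(z)=2z(A^2-z^2)^{-1}$. It is odd in $z$ and equals $2i\int_0^\infty e^{izs}\cos(sA)\,ds$ when $\Im z>0$. Hence
\begin{equation}\label{eq:res}
|\langle R(z)v,\phi\rangle|\le\frac{2e^{-a|\Im z|}}{|\Im z|}\|v\|\qquad\text{if $v$ vanishes outside $\omega$}.
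\end{equation}
Let $\nu$ be the spectral measure of $\phi$ for $A$. Some moment of $\nu$ is infinite. Otherwise $\phi$ would be in the domain of every power of $L$, hence smooth by interior elliptic regularity.

\step{Step 2: a holomorphic function attached to a control.}
Let $J\subset(K,\infty)$ be a compact interval. Steering $e^{T\rho(A)}\one_J(A)\phi$ to zero provides $v\in L^2((0,T)\times\omega)$ such that
\[
\one_J(A)\phi=\int_0^Te^{-t\rho(A)}v(t)\,dt,\qquad\|v\|\le C\sup_Je^{T\Re\rho}.
\]
Here $C$ does not depend on $J$, by the closed graph theorem. For $z\in D\setminus\R$, set
\[
\Psi(z)=\int_0^Te^{-t\rho(z)}\langle R(z)v(t),\phi\rangle\,dt.
\]
The function $2z(e^{-t\rho(z)}-e^{-t\rho(\xi)})/(\xi^2-z^2)$ is holomorphic in $z\in D$. It is bounded uniformly for $\xi\ge0$, $t\in[0,T]$ and $z$ in a compact subset of $D$. By the spectral theorem,
\begin{equation}\label{eq:Psi}
\Psi(z)=\int_J\frac{2z}{\xi^2-z^2}\,d\nu(\xi)+H(z),\qquad H\text{ holomorphic on }D.
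\end{equation}
In particular, $\Psi$ extends holomorphically to $D\setminus J$.

\step{Step 3: conclusion under (a).}
Take $J=[\lambda,\lambda+1]$ with $\lambda$ large, $n=\lfloor c\lambda\rfloor$ and $\varrho=2n/a$. We fix $c>0$ so small that the disc $|z-\lambda|\le\varrho$ lies in $\mathcal C\cap\{\Re z>\lambda/2\}$. The polynomial $G(z)=(1-(z-\lambda)^2/\varrho^2)^n$ is at least $1/2$ on $J$. On the boundary of the disc, $|G(z)|=(a|\Im z|/n)^n$, and \eqref{eq:res} gives
\[
|G\Psi|\le e^{o(\lambda)}\sup_{y>0}\,(y/n)^{n-1}e^{-y}\le e^{-c\lambda+o(\lambda)}.
\]
By \eqref{eq:Psi}, the integral of $G\Psi$ on this circle is $-2\pi i\int_JG\,d\nu$. So $\nu([\lambda,\lambda+1])\le e^{-c\lambda+o(\lambda)}$, and all the moments of $\nu$ are finite. This contradicts Step 1.

\step{Step 4: conclusion under (b).}
By Step 1, we can fix $J$ with $\nu(J)>0$. We claim that
\begin{equation}\label{eq:decay}
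|\Psi(z)|\le Ce^{-a|\Im z|}\qquad\text{for $z\in D$ with $|z|$ large.}
\end{equation}
If $|\Im z|\ge1$, this follows from \eqref{eq:res}. Otherwise the disc $|\zeta-\Re z|\le2$ lies in $\mathcal C\setminus J$. By \eqref{eq:res}, $(4-(\zeta-\Re z)^2)\Psi(\zeta)$ is uniformly bounded on its boundary, and the maximum principle gives \eqref{eq:decay}.

For large $\varrho$, the function $\Psi\circ\psi$ is thus bounded and holomorphic on $\{\Re\mu>0,\ |\mu|>\varrho\}$. This region is mapped conformally onto a half-plane by $\mu\mapsto\mu-\varrho^2/\mu$. By \eqref{eq:decay} and (b),
\[
\int_{|s|>\varrho}\log|\Psi(\psi(is))|\,\frac{ds}{s^2}=-\infty.
\]
A nonzero bounded holomorphic function on a half-plane has a finite logarithmic integral, so $\Psi\circ\psi=0$. Since $\psi$ is open and $D\setminus J$ is connected, $\Psi=0$. Integrating \eqref{eq:Psi} around $J$ gives $\nu(J)=0$, a contradiction.
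\end{proof}

\section{The minimal time on the line and on the torus}\label{sec:main}
From now on $\Omega=\R$ or $\T$, and $\|\cdot\|$ is the norm of $L^2(\Omega)$.

\subsection{Lower bounds}\label{sec:lower}
\begin{proof}[Proof of the lower bounds in Theorem~\ref{th:main}]
Assume that \eqref{eq:obs} holds in time $T$. Let $\gamma=\alpha$ if $\alpha>1/2$, and $\gamma=1$ otherwise. Let $\vartheta=\pi/(2\gamma)<\pi$ and $\sigma=\sin\vartheta$. On the sector $\Sigma=\{|\arg\xi|<\vartheta\}$ we have $\Re\xi^\alpha\ge0$. Fix a point $x_0$ and translate it to $0$. No constant below depends on $x_0$, nor on the truncation parameter $M>0$.

\step{Step 1: construction of a solution.}
For $0<|r|<1/4$, let $\Lambda(r)=N_\omega(0,r)/(4|r|)$. On each side of $0$, it is nonincreasing in $|r|$. For $\lambda>0$, let
\[
r_\pm(\lambda)=\big|\{r\in(0,\tfrac14):\Lambda(\pm r)\ge\lambda\}\big|,\qquad m_\pm(\lambda)=\min\big(M,\sigma\lambda r_\pm(\lambda)\big).
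\]
If $0<x<r<r_\pm(\lambda)$, then $4\lambda r\le N_\omega(0,\pm r)\le N_\omega(0,\pm x)$. It follows that
\begin{equation}\label{eq:legendre}
m_\pm(\lambda)-\sigma\lambda x\le\begin{cases}N_\omega(0,\pm x)/4&\text{if }0<x<1/4,\\-\sigma\lambda(x-1/4)&\text{if }x\ge1/4.\end{cases}
\end{equation}
Let $F$ be a bounded outer function on $\Sigma$ with $\log|F(\lambda e^{\pm i\vartheta})|=m_\pm(\lambda)$ almost everywhere. The Poisson formula in the variable $\xi^\gamma$ reads
\begin{equation}\label{eq:poisson}
\xi^{-\gamma}\log|F(\xi)|=\frac\gamma\pi\int_0^\infty\frac{m_+(\lambda)+m_-(\lambda)}{\xi^{2\gamma}+\lambda^{2\gamma}}\lambda^{\gamma-1}d\lambda\qquad(\xi>0).
\end{equation}
We consider the solution on $\R$ given by
\[
g(t,x)=\int_0^\infty\frac{\xi F(\xi)}{(1+\xi)^3}e^{ix\xi-t\xi^\alpha}d\xi.
\]

\step{Step 2: upper bound on the observation.}
For $\pm x>0$, we rotate the path to $\arg\xi=\pm\vartheta$, reaching this boundary ray by dominated convergence. For all $t\ge0$ this gives
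\[
|g(t,x)|\le C\int_0^\infty e^{m_\pm(\lambda)-\sigma\lambda|x|}\frac{\lambda\,d\lambda}{(1+\lambda)^3}.
\]
By \eqref{eq:legendre}, $|g(t,x)|\le Ce^{N_\omega(0,x)/4}$ for $0<|x|<1/4$, and $|g(t,x)|\le Cx^{-2}$ for $|x|\ge1/4$. With $V(x)=|\omega\cap[0,x]|$, we have
\[
\int_{\omega\cap(0,1/4)}e^{N_\omega(0,x)/2}dx=\int_{\omega\cap(0,1/4)}V(x)^{-1/2}dx=2V(\tfrac14)^{1/2}\le1,
\]
and likewise on the left of $0$. So $\|g\|_{L^2((0,T)\times\omega)}\le C$. If $\Omega=\T$, the same bound holds for $\sum_{k\in\Z}g(t,x+2\pi k)$. By the Poisson summation formula, this is a solution on $\T$ whose Fourier coefficients are $jF(j)(1+j)^{-3}e^{-tj^\alpha}$, $j\ge1$.

\step{Step 3: use of the observability inequality.}
By \eqref{eq:obs} and Plancherel's theorem, each interval $[j,j+1]$, $j\ge1$, contains a point $\xi$ where $\log|F(\xi)|\le T\xi^\alpha+2\log\xi+C$. The quantity \eqref{eq:poisson} is nonincreasing in $\xi$, so it is at most $(T+o(1))\xi^{\alpha-\gamma}$ as $\xi\to\infty$, uniformly in $x_0$ and $M$. Letting $M\to\infty$ and using Tonelli's theorem, we get
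\begin{equation}\label{eq:key}
\frac{\sigma\gamma}\pi\int_{-1/4}^{1/4}\bigg(\int_0^{\Lambda(r)}\frac{\lambda^\gamma\,d\lambda}{\xi^{2\gamma}+\lambda^{2\gamma}}\bigg)dr\le(T+o(1))\,\xi^{\alpha-\gamma}.
\end{equation}

\step{Step 4: conclusion.}
If $\alpha=1$, then $\sigma=\gamma=1$, and the inner integral is at least $\log N_\omega(0,r)-\log\xi$. We restrict the outer integral to $|r|<\epsilon$, take the supremum over $x_0$, let $\epsilon\to0$, and finally let $\xi\to\infty$. This gives $W_1(\omega)/\pi\le T$.

If $1/2<\alpha<1$, the inner integral is at least $(\Lambda(r)^{1-\alpha}-\xi^{1-\alpha})/(2-2\alpha)$. The same limits give $c_\alpha W_\alpha(\omega)\le T$.

If $\alpha\le1/2$, then $\sigma=\gamma=1$. When $\xi\le\Lambda(r)$, the inner integral is at least $\frac12\log2$ on the whole segment between $0$ and $r$. So \eqref{eq:key} gives $|r|\xi^{1-\alpha}\le\frac{2\pi}{\log2}(T+o(1))$. We let $\xi$ increase to $\Lambda(r)$, which is at least $1/(4|r|)$, take the supremum over $x_0$, and let $r\to0$. This gives $c_\alpha S_\alpha(\omega)\le T$.
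\end{proof}

\subsection{A local observability inequality}\label{sec:local}
We fix the parameters of Proposition~\ref{prop:strip}, and two further constants $q$ and $C_1$, as follows:
\begin{align*}
&\text{if }\alpha<1:&&m=4,&&\theta=3/4,&&q=5/4,&&C_1=2^{1-\alpha}C_0/(1-q^{\alpha-1});\\
&\text{if }\alpha=1:&&m\ge6,&&\theta=4/m,&&q=m/5,&&C_1=\log m/(\pi\log q).
\end{align*}
In both cases $q>1>q\theta$. In the second one, $C_1\to1/\pi$ as $m\to\infty$. With $n$ and $\ell$ as in Hypothesis~\ref{hyp}, let
\[
\Phi_k(\mu)=\prod_{j\ge k}(1+2^{-j}\mu)^{-n}.
\]
Then $|\Phi_k|\le1$ on $\Pi$. By dominated convergence, $\Phi_0(\mu)=e^{-o(\mu)}$ as $\mu\to+\infty$.

\begin{proposition}\label{prop:local}
There is $N_*$, depending only on $m$ and $\alpha$, with the following property. Let $x_0\in\R$, $\tau>0$ and $N_0\ge N_*$. Assume that every open interval $I\ni x_0$ with $|\omega\cap I|\le e^{-N_0/2}$ satisfies
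\begin{equation}\label{eq:lochyp}
|I|\le\frac14\qquad\text{and}\qquad C_1\sup_{x\in I}\int_{I-x}\Theta_\alpha(x,r)\,dr\le\tau.
\end{equation}
Then for every $g\in\mathcal S$,
\[
[\Phi_0(B)g]_{\tau,x_0}^2\le e^{2\ell N_0}\int_{\omega\cap(x_0-1,x_0+1)}[g]_{0,y}^2\,dy.
\]
\end{proposition}
\begin{proof}
Let $J=(x_0-1,x_0+1)$, $N_k=q^kN_0$, $M_k=e^{\ell N_k}$ and $g_k=\Phi_k(B)g$. If the inequality fails, we can normalize $g$ so that $\int_{\omega\cap J}[g]_{0,y}^2dy\le1$ and $[g_0]_{\tau,x_0}>M_0$. Since $|1+\mu|\le2^k|1+2^{-k}\mu|$ on $\Pi$, Lemma~\ref{lem:calc} gives
\begin{equation}\label{eq:moll}
[g_k]_{t,x}\le[g]_{0,x},\qquad[(1+B)^ng_k]_{t,x}\le2^{kn}[g_{k+1}]_{t,x}\qquad(t\ge0).
\end{equation}

\step{Step 1: nested admissible intervals.}
Let $E_k=\{x:[g]_{0,x}\le e^{N_k}\}$. Let $U_k$ be the union of the open intervals $I'\subset J$ such that $|E_k\cap I'|<e^{-N_k}|I'|$. Then $U_{k+1}\subset U_k$, and $J\setminus E_k\subset U_k$ because $E_k$ is closed.

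A compact subset of $U_k$ can be covered by finitely many such intervals, with no point in more than two of them. So $|E_k\cap U_k|\le4e^{-N_k}$. By Chebyshev's inequality, $|(\omega\cap J)\setminus E_k|\le e^{-2N_k}$. Therefore
\begin{equation}\label{eq:U}
|\omega\cap U_k|\le e^{-N_k/2}.
\end{equation}

Let $(a,b)$ be a component of $U_k$ of length at most $1$ with $a,b\in J$, and let $0<w\le b-a$. Since $a\notin U_k$, we have $|E_k\cap(a-\eta,a+w)|\ge e^{-N_k}w$ for all small $\eta>0$, and similarly at $b$. Letting $\eta\to0$ shows that $(a,b)$ is $N_k$-admissible for $g$. By \eqref{eq:moll}, it is also $N_k$-admissible for $g_k$.

\step{Step 2: the total time of a nested family.}
Let $I_0\supset\dots\supset I_k$, where $I_j$ is a component of $U_j$ and $x_0\in I_0$. By \eqref{eq:U}, $I_0$ satisfies \eqref{eq:lochyp}, so Step 1 applies to every $I_j$. Let $\delta_j$ be the time that Proposition~\ref{prop:strip} associates with $I_j$ and $N_j$. We claim that
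\begin{equation}\label{eq:time}
\delta_0+\dots+\delta_k\le\tau.
\end{equation}
Pick $x\in I_k$. If $x+r\in I_j$, then $N_j\le2N_\omega(x,r)$ by \eqref{eq:U}. For $\alpha<1$, we have $|I_j|^\alpha\le\int_{I_j-x}|r|^{\alpha-1}dr$, and summing a geometric series gives
\[
\sum_j\delta_j\le C_0\int_{I_0-x}|r|^{\alpha-1}\sum_{j:\,N_j\le2N_\omega(x,r)}N_j^{1-\alpha}\,dr\le C_1\int_{I_0-x}\Theta_\alpha(x,r)\,dr.
\]
For $\alpha=1$ and $N_*\ge2q$, at most $\log N_\omega(x,r)/\log q$ indices satisfy $N_j\le2N_\omega(x,r)$. Hence
\[
\sum_j\delta_j=\frac{\log m}\pi\sum_j|I_j|\le C_1\int_{I_0-x}\Theta_1(x,r)\,dr.
\]
In both cases \eqref{eq:time} follows from \eqref{eq:lochyp}.

\step{Step 3: iteration.}
We construct nested components $I_k$ of $U_k$ and points $x_k\in I_k$ such that
\begin{equation}\label{eq:chain}
[g_k]_{t_k,x_k}>M_k^\theta,\qquad\text{where } t_k=\tau-\sum_{j<k}\delta_j\ge0.
\end{equation}
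As $M_k^\theta\ge e^{N_k}$, any point of $J$ that satisfies \eqref{eq:chain} lies outside $E_k$, hence in $U_k$. For $k=0$, the point $x_0$ satisfies \eqref{eq:chain}, and we let $I_0$ be its component in $U_0$.

Suppose the construction done up to $k$. By \eqref{eq:time}, $t_{k+1}\ge0$. By \eqref{eq:chain}, the conclusion of Proposition~\ref{prop:strip} fails for $g_k$, $I_k$, $N_k$ and $t=t_{k+1}$. So $[(1+B)^ng_k]_{t_{k+1},I_k}>M_k$, and \eqref{eq:moll} gives
\[
[g_{k+1}]_{t_{k+1},I_k}>2^{-kn}M_k\ge M_k^{q\theta}=M_{k+1}^\theta.
\]
The middle inequality holds once $N_*$ is so large that $(1-q\theta)\ell q^kN_*\ge kn\log2$ for all $k$. Thus some $x_{k+1}\in I_k$ satisfies \eqref{eq:chain} at rank $k+1$. Its component $I_{k+1}$ in $U_{k+1}\subset U_k$ is contained in $I_k$.

We conclude that $[g]_{0,x_k}>M_k^\theta\to\infty$. This is impossible, since $[g]_{0,x}$ is bounded.
\end{proof}

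\subsection{Upper bounds}
Let $\mathcal S_\Omega\subset\mathcal S$ consist of the solutions whose initial datum is in $L^2(\Omega)$ and has compact Fourier support in $\{|\xi|\ge1\}$. For $g\in\mathcal S_\Omega$, let
\[
\mathcal O(g)^2=\int_\omega[g]_{0,y}^2\,dy=\int_0^\infty e^s\|g(s)\|_{L^2(\omega)}^2ds,
\]
where $\omega$ is viewed as a subset of $\Omega$. We first show that observing for an infinite time does no harm.

\begin{lemma}\label{lem:finite}
Assume that $\inf_x|\omega\cap[x,x+1]|>0$, and that for some $\tau,C>0$ we have $\|g(\tau)\|\le C\mathcal O(g)$ for all $g\in\mathcal S_\Omega$. Then $T_*(\omega)\le\tau$.
\end{lemma}
\begin{proof}
Let $T>\tau$ and write $\mathcal O_T(g)=\|g\|_{L^2((0,T)\times\omega)}$. On $\mathcal S_\Omega$ we have $\|g(s)\|\le e^{T-s}\|g(T)\|$ for $s\ge T$, so $\mathcal O(g)^2\le e^T(\mathcal O_T(g)^2+\|g(T)\|^2)$. For any solution $g$, the part of $g(0)$ with frequencies $|\xi|<1$ has norm at most $e^T\|g(T)\|$. By density, all $L^2$ solutions therefore satisfy
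\[
\|g(\tau)\|\le C_2\big(\mathcal O_T(g)+\|g(T)\|\big).
\]
Choose $\mu_0$ with $C_2e^{-(T-\tau)\mu_0}\le1/2$, and $\chi\in C_c([0,\infty))$ equal to $1$ on $[0,\mu_0]$. Then
\begin{equation}\label{eq:weak}
\|g(\tau)\|\le2C_2\big(\mathcal O_T(g)+\|\chi(A^\alpha)g(\tau)\|\big).
\end{equation}
Under our assumption on $\omega$, functions with Fourier support in a fixed compact set satisfy $\|f\|\le C_3\|f\|_{L^2(\omega)}$. On $\R$ this is the Logvinenko--Sereda theorem (see \cite{Kov}). On $\T$ it follows from finite dimension.

The functions $\mu\mapsto\int_0^{T-\tau}k(s)e^{-s\mu}ds$, $k\in L^2$, are dense in $C_0([0,\infty))$. Indeed, a finite measure that annihilates them has a Laplace transform vanishing on an interval, so it is zero. Thus for every $\eta>0$ there is $k$, independent of $g$, such that
\[
\Big\|\chi(A^\alpha)g(\tau)-\int_0^{T-\tau}k(s)g(\tau+s)\,ds\Big\|\le\eta\|g(\tau)\|.
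\]
It follows that $\|\chi(A^\alpha)g(\tau)\|\le C_3\|k\|_{L^2}\mathcal O_T(g)+C_3\eta\|g(\tau)\|$. For small $\eta$, the last term is absorbed in \eqref{eq:weak}. As $\|g(T)\|\le\|g(\tau)\|$, we obtain \eqref{eq:obs}.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{th:main}]
Assume that $W_\alpha(\omega)<\infty$, and let $\tau>C_1W_\alpha(\omega)$. Choose $\epsilon\le1/4$ with $C_1\sup_x\int_{-\epsilon}^\epsilon\Theta_\alpha(x,r)\,dr\le\tau$. Since $\Theta_\alpha(x,r)$ is nonincreasing in $r>0$, we have $\sup_xN_\omega(x,\epsilon)<\infty$. In particular, $\omega$ satisfies the first assumption of Lemma~\ref{lem:finite}.

Fix $N_0\ge N_*$ with $N_0>2\sup_xN_\omega(x,\epsilon)$. Every interval with $|\omega\cap I|\le e^{-N_0/2}$ is shorter than $\epsilon$, so it satisfies \eqref{eq:lochyp}. We integrate the inequality of Proposition~\ref{prop:local} over $x_0\in\Omega$ and get
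\[
\int_\tau^\infty e^s\|\Phi_0(B)g(s)\|^2ds\le2e^{2\ell N_0}\mathcal O(g)^2\qquad(g\in\mathcal S_\Omega).
\]
Let $\eta>0$. The left-hand side is at least $\eta\|\Phi_0(B)g(\tau+\eta)\|^2$. Since $\Phi_0(\mu)=e^{-o(\mu)}$, this is at least $c_\eta\|g(\tau+2\eta)\|^2$. Lemma~\ref{lem:finite} gives $T_*(\omega)\le\tau+2\eta$, and so $T_*(\omega)\le C_1W_\alpha(\omega)$. If $\alpha=1$, letting $m\to\infty$ gives the constant $1/\pi$.
\end{proof}

\appendix
\section{Two examples}
\subsection{Failure of the integral criterion for $\alpha\le1/2$}\label{app:counter}
\begin{proof}[Proof of Theorem~\ref{th:counter}]
Let $\beta=\alpha/(1-\alpha)\le1$. Choose $r_1<1/4$ so small that
\[
\varphi(r)=r^{-\beta}\big(\log(1/r)\big)^{-1/(1-\alpha)}
\]
decreases on $(0,r_1]$, and extend $\varphi$ by the constant $\varphi(r_1)$ for $r\ge r_1$. Let $d(x)$ be the distance from $x$ to $0$ in $\Omega$.

\step{Step 1: the set.}
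Let $\omega$ be the union of $\Omega\setminus[-1,1]$ and of the open intervals with center $y$ and radius $4^{-j}e^{-\varphi(|y|)}$, for $j\ge1$ and $y\in2^{-j}\Z$, $0<|y|\le2$. Such an interval meets $[0,r]$ only if $0<y\le2r$. So $|\omega\cap[0,r]|\le4re^{-\varphi(2r)}$ for $r\le1/4$. Hence $\Theta_\alpha(0,r)\ge c/(r\log(1/r))$ for small $r>0$, and $W_\alpha(\omega)=+\infty$.

On the other hand,
\begin{equation}\label{eq:ex}
|\omega\cap I|\ge c|I|^2e^{-\varphi(d(x)/2)}\qquad\text{if }|I|\le1/4,\ x\in\bar I,\ d(x)>0.
\end{equation}
It is enough to check this when $I$ meets $[-1,1]$. The quarter of $I$ farthest from $0$ then lies in $\{|y|\ge d(x)/2\}$, and it contains one of our intervals with $|I|/32<2^{-j}\le|I|/16$.

\step{Step 2: observation away from $0$.}
Let $0<\tau<1$ and $d(x_0)>0$. Set $N_0=4\varphi(d(x_0)/4)+C_\tau$, where $C_\tau$ is large and independent of $x_0$. Let $I\ni x_0$ satisfy $|\omega\cap I|\le e^{-N_0/2}$. By \eqref{eq:ex}, applied to a subinterval if necessary,
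\[
|I|\le e^{-N_0/8}\le\min\big(1/4,\,d(x_0)/2\big).
\]
Using \eqref{eq:ex} again, we get $N_\omega(x,r)\le N_0/4+2\log(1/|r|)\le4\log(1/|r|)$ whenever $x,x+r\in I$. So \eqref{eq:lochyp} holds if $C_\tau$ is large enough.

Let $\varphi_1(x)=4\ell\varphi(d(x)/4)$, $g\in\mathcal S_\Omega$ and $h=(1+B)^{-n}\Phi_0(B)g$. By Proposition~\ref{prop:local} and Lemma~\ref{lem:calc},
\[
[h]_{\tau,x}^2+[\partial_x^2h]_{\tau,x}^2\le Ce^{2\varphi_1(x)}\int_{\omega\cap(x-1,x+1)}[g]_{0,y}^2\,dy.
\]
On the unit segment that starts at $x$ and points away from $0$, we have $\varphi_1\le\varphi_1(x)$. Taylor's formula on this segment gives the same bound for $[\partial_xh]_{\tau,x}^2$, with $(x-2,x+2)$ in place of $(x-1,x+1)$. By Lemma~\ref{lem:calc}, it also holds for the parts $h_\pm=\frac12(h\mp iB^{-p}\partial_xh)$ with positive and negative frequencies. Integrating in $x$,
\begin{equation}\label{eq:weighted}
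\int_\tau^\infty\|e^{-\varphi_1}h_\pm(s)\|^2ds\le C\mathcal O(g)^2.
\end{equation}

\step{Step 3: removal of the weight.}
The function $\varphi_1$ is integrable near $0$. This is where we use $\alpha\le1/2$. Let $P(y)$ be the supremum of its Poisson integral at height $y\le1$. Since $\varphi_1$ is a nonincreasing function of $d(x)$,
\[
P(y)\le C+\int_{-1}^1\frac{y\,\varphi_1(r)}{y^2+r^2}\,dr=o(y^{-\beta})\qquad(y\to0).
\]
The last estimate follows from $\varphi(r)=o(r^{-\beta})$ if $\beta<1$, and from dominated convergence if $\beta=1$.

Let $O$ be an outer function of the upper half-plane with boundary modulus $e^{-\varphi_1}$, periodic if $\Omega=\T$. Then $Oh_+(s)$ belongs to the Hardy space, and $|O(x+iy)|\ge e^{-P(y)}$. The same argument applies to $\overline{h_-}$, and we obtain
\[
\|e^{-yA}h_\pm(s)\|\le e^{P(y)}\|e^{-\varphi_1}h_\pm(s)\|.
\]
With \eqref{eq:weighted}, this gives $\|e^{-yA}h(2\tau)\|\le Ce^{P(y)}\mathcal O(g)$. For $j\ge1$ we take $y=\tau j^{\alpha-1}/4$. Then $P(y)=o(j^\alpha)$, and $y|\xi|\le\tau j^\alpha/2$ when $j\le|\xi|<j+1$. Since $(1+\mu)^{-n}\Phi_0(\mu)=e^{-o(\mu)}$, we find
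\[
\|\one_{[j,j+1)}(A)g(3\tau)\|\le Ce^{-\tau j^\alpha/2+o(j^\alpha)}\mathcal O(g).
\]
Summing over $j$ and applying Lemma~\ref{lem:finite} gives $T_*(\omega)\le3\tau$. As $\tau$ is arbitrary, $T_*(\omega)=0$.
\end{proof}

\subsection{Every minimal time occurs for $\alpha=1$}\label{app:time}
Let $T>0$. For $j\ge3$, let $I_j=[2^{-j},2^{-j}+4^{-j}]$ and $\eta_j=\exp(-e^{\pi T4^j})$. Let $\omega_j$ be the part of the interior of $I_j$ covered by the open intervals of radius $\eta_j4^{-i-1}$ centered on $2^{-i}\Z\cap(0,1)$, $i\ge1$. Then $|\omega_j|\le\eta_j$, and $|\omega_j\cap I|\ge c\eta_j|I|^2$ for every interval $I\subset I_j$. Let $\omega$ be the dense open set obtained from $\Omega\setminus\{0\}$ by replacing each $I_j$ with $\omega_j$.

If $x,x+r\in I_j$, then $\Theta_1(x,r)\ge\pi T4^j$. So $W_1(\omega)\ge\pi T$. Conversely, for given $x$, at most one index $j$ satisfies $\operatorname{dist}(x,I_j)<4^{-j}$. Let $Z$ be the set of the endpoints of the intervals $I_i$, and $\varrho=\min(|r|,\operatorname{dist}(x+r,Z))$. Then
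\[
\Theta_1(x,r)\le\pi T4^j\one_{I_j}(x+r)+\log\big(C\log(1/\varrho)\big),
\]
where the first term is omitted if there is no such $j$. The integral of the second term over $|r|<\epsilon$ tends to $0$ with $\epsilon$, uniformly in $x$. Hence $W_1(\omega)=\pi T$, and Theorem~\ref{th:main} gives $T_*(\omega)=T$.

\end{document}
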